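\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,mdframed,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\T}{^\intercal}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\detk}{\det\nolimits_k}
\DeclareMathOperator{\opt}{OPT}
\DeclareMathOperator{\rel}{rel}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\adv}{adv}
\DeclareMathOperator{\tr}{tr}

\title{Beyond Composable Core-sets:\\ The Pass and Round Complexity of Determinant Maximization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The $k$-determinant maximization problem has an offline $e^k$-approximation, whereas composable core-sets must lose a factor of $k^{k(1-o(1))}$. We determine how much adaptivity is needed to close this gap.

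For streams, we show that the best factor achievable with $p\ge2$ passes and polynomial space is $\Theta(\log^{(p-1)}k)^k$, where $\log^{(p-1)}$ is the iterated logarithm, until the base becomes a constant. Thus $\log^*k\pm O(1)$ passes are necessary and sufficient for a $2^{O(k)}$-approximation. A constant number of further passes brings the base arbitrarily close to $e$, which is optimal. The algorithm is deterministic, and its space does not depend on the length of the stream. The lower bound is unconditional and holds for randomized algorithms with $2^{\sqrt k}$ bits of memory. The same pass complexity holds for John ellipsoids, which answers a question of Woodruff and Yasuda.

For distributed inputs the answer is very different. With $r$ rounds the best factor is $(k^{1/r}\log^{\pm O(1)}k)^k$, and $\tilde\Theta(\log k)$ rounds are necessary and sufficient for $2^{O(k)}$. The protocol is based on an interactive version of spectral spanners.
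\end{abstract}

\section{Introduction}
Given vectors $V\subset\R^d$ and an integer $2\le k\le d$, the \emph{$k$-determinant maximization} problem asks for $k$ vectors of $V$ that span a parallelepiped of the largest squared volume. We denote this value by $\opt$. This is the MAP problem for determinantal point processes, and for $k=d$ its convex relaxation is the John ellipsoid problem. When $V$ fits in memory, there is an $e^k$-approximation \cite{Nik15}.

Indyk, Mahabadi, Oveis Gharan and Rezaei \cite{IMOR20} studied the problem on streaming and distributed data. Using spectral spanners, they built composable core-sets with factor $\tilde O(k)^k$. They also showed that core-sets of polynomial size must lose $k^{k(1-o(1))}$. A core-set, however, is computed without any knowledge of the remaining data. Their result therefore leaves open whether the loss is inherent to these models, and if so, how many passes or rounds it takes to remove it. In this paper we answer both questions.

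Let the input consist of integer vectors with $\|v\|^2\le2^L$, where $L\ge1$, and define
\[
\ell_1=\min\{k,L\},\qquad \ell_{p+1}=1+\ln\ell_p .
\]
Up to an additive constant, $\ell_p$ is the $(p-1)$-fold iterated logarithm of $\ell_1$. It becomes $O(1)$ at $p=\log^*\ell_1\pm O(1)$.

\begin{theorem}[Main, upper bound]\label{thm:up}
For every $p\ge1$ there is a deterministic polynomial time $p$-pass algorithm that stores $O(kL)$ vectors and finds an $O(\ell_p)^k$-approximate solution.

Furthermore, for $0<\delta\le1$, one can find a $((1+\delta)e)^k$-approximate solution with $\log^*\ell_1+O(1/\delta)$ passes and $O(kL/\delta^2)$ stored vectors.
\end{theorem}

So the base falls from $k$ to $\log k$ with a second pass, to $\log\log k$ with a third, and so on. Our next theorem shows that every step of this sequence is necessary, even if one only wants to estimate $\opt$.

\begin{theorem}[Main, lower bound]\label{thm:low}
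There is a constant $c>0$ such that the following holds for $d=k$, $L\ge4\log_2k$ and $s\ge k$. Suppose a randomized $p$-pass algorithm with $s$ bits of memory estimates $\opt$ within a factor $\gamma$.
\begin{enumerate}
\item If $p=1$, then $\gamma\ge(c\min\{L,k/\log_2s\})^k$.
\item If $p\ge2$ and $s\le2^{\sqrt k}$, then $\gamma\ge(c\,\ell_p)^k$.
\end{enumerate}
\end{theorem}

We also show that no reasonable number of passes can improve the base $e$ (Proposition~\ref{prop:e}).

\paragraph{John ellipsoids.} Let $k=d$. Following \cite{CCLY19}, a \emph{$(1+\delta)$-approximate John ellipsoid} is given by a matrix $M=\sum_vx_vvv\T$ with $x\ge0$, $\sum_vx_v=d$, and $v\T M^{-1}v\le1+\delta$ for all $v\in V$. Woodruff and Yasuda \cite{WY24} compute one in $O(\delta^{-1}\log(n/d))$ passes, where $n=|V|$. They ask whether fewer passes suffice or many are necessary. For constant $\delta$ we find the answer up to an additive constant.

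\begin{corollary}\label{cor:john}
A $(1+\delta)$-approximate John ellipsoid can be computed deterministically in $\log^*\min\{d,L\}+O(1/\delta)$ passes, storing $O(dL/\delta^2)$ vectors.

Conversely, fix $C\ge1$ and let $L\ge4\log_2d$. With $2^{\sqrt d}$ bits of memory, $\log^*\min\{d,L\}-O_C(1)$ passes are needed to find an origin-centered ellipsoid that contains $V$ and has at most $C^d$ times the minimum volume.
\end{corollary}

\subsection{Distributed Determinant Maximization}
Now let $V$ be split arbitrarily among machines that talk to a coordinator in rounds. A composable core-set is a particular kind of one-round protocol.

\begin{theorem}\label{thm:dup}
For every $r\ge1$ there is a deterministic $r$-round protocol that finds an $O(rk^{1/r})^k$-approximate solution. There is also a deterministic $O(\log k)$-round protocol that finds a $2^{O(k)}$-approximate solution. In each round, each machine sends $O(k^2)$ vectors and the coordinator broadcasts $O(k(r+\log k))$ vectors.
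\end{theorem}

\begin{theorem}\label{thm:dlow}
Let $d=k$ and $s\ge k$. Suppose a randomized $r$-round protocol, in which each machine sends $s$ bits per round, estimates $\opt$ within a factor $\gamma$. Then, for an absolute constant $c>0$,
\[
\gamma\ge\left(\frac{c\,(k/\log_2s)^{1/r}}{\log_2k}\right)^k .
\]
This holds even with at most $k$ machines and $L=O(\log k)$.
\end{theorem}

For $r=1$, this extends the lower bound of \cite{IMOR20} from subsets of the input to arbitrary messages. For $s=\mathrm{poly}(k)$, it shows that a $2^{O(k)}$-approximation needs $\Omega(\log k/\log\log k)$ rounds, compared with $\log^*k+O(1)$ passes. We leave open the remaining $\log\log k$ factor in the number of rounds.

\subsection{Overview of the Techniques}
We work with multisets of input vectors, viewed as solutions of the convex relaxation. The \emph{gap} of a multiset is, roughly, the $k$-th root of its approximation factor.

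\paragraph{Step 1: passes.} Start from a multiset of size $m$ and gap $\alpha$. During a pass, add every vector that raises the objective by a factor of $1+k/m$. Suppose the multiset grows to size $(1+\mu)m$. Marginal gains only decrease, so the rejected vectors certify that the new gap is at most $1+\mu$. On the other hand, the gains of the accepted vectors multiply, so the new gap is also at most about $\alpha(1+\mu)e^{-\mu}$. The worst case is $\mu=\ln\alpha$, and a pass therefore replaces $\alpha$ by about $1+\ln\alpha$.

\paragraph{Step 2: rounds.} In dual form, a spectral spanner is a subset such that every ellipsoid containing it contains all the vectors after scaling by about $\sqrt d$. We let a machine choose subsets adaptively, against a growing sequence of ellipsoids. The machine tracks the Schatten $t$-norm of an ellipsoid that encloses its own vectors. In each round it can raise $t$ by one while keeping the $t$-th power of this norm below $d$. After $r$ rounds the squared scaling factor is $d^{1/r}$.

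\paragraph{Lower bounds.} We embed many instances in nearly orthogonal subspaces. Later, longer vectors make all but one of these instances irrelevant, and the algorithm cannot know which one will survive. Repeating this $T$ times inside a shrinking subspace, doubling the lengths each time, costs a one-pass algorithm $\Omega(T)$ per dimension. The resulting instance has lengths up to $2^{T}$, so hiding it for one more pass takes $2^{O(T)}$ times as many dimensions. This produces the tower. In the distributed model the lengths need not grow, and each round multiplies the dimension by roughly the same factor.

\paragraph{Paper organization.} Section~\ref{sec:pre} collects notation and basic facts. Sections~\ref{sec:stream} and~\ref{sec:dist} prove Theorems~\ref{thm:up} and~\ref{thm:dup}. Section~\ref{sec:app} proves Corollary~\ref{cor:john}, and Section~\ref{sec:low} contains the lower bounds.

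\subsection{Related work}
Simpler core-sets with factor $k^{O(k)}$ appear in \cite{MIOR19,GMS23}. Bhaskara et al.\ \cite{BKLZ20} obtain $k^{O(k)}$ in one pass by local search with a stash, and our first pass builds on this idea. Mahabadi et al.\ \cite{MRWZ20} give a one-pass $O(Ck)^k$-approximation in space $n^{O(1/C)}d$. They also use set disjointness to rule out $c^k$ in one pass for some constant $c>1$.

The closest algorithmic work is by Woodruff and Yasuda \cite{WY22}, who keep the vectors of large online leverage score and bound their number by the growth of a determinant; see also \cite{MMO22}. For $k=d$ and entries bounded by $\mathrm{poly}(n)$, their core-set already implies a one-pass $O(\log n)^d$-approximation. Our treatment of the low-rank prefix of the stream is a variant of their pseudodeterminant argument. We know of no earlier small-space algorithm that reaches $2^{O(k)}$ in a number of passes that is $o(\log k)$ and independent of $n$. Nor do we know of a lower bound on the passes needed for this factor.

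Adding, exchanging and greedily deleting vectors are classical steps in optimal design \cite{Wyn70,MSTX19,AB13}. The designs in Section~\ref{sec:dist} belong to Kiefer's family \cite{Kie74}. Nearly orthogonal vectors were used for lower bounds in \cite{AS15,IMOR20}. Our proofs follow the pass and round elimination method \cite{GM08,AK18,AKNS24}, and the independent decoys of Section~\ref{sec:rounds} follow \cite{ANRW15}. Offline determinant maximization under partition constraints, which we do not consider, was recently studied in \cite{SV26,BX26}.

\section{Preliminaries}\label{sec:pre}
\subsection{Linear Algebra}
Let $\detk(A)$ be the $k$-th elementary symmetric polynomial $e_k$ of the eigenvalues of $A$. For a PSD matrix $A$ of rank at least $k$, define
\[
G(A)=\nabla\ln\detk(A),\qquad\lambda(A)=\detk(A)/\det\nolimits_{k-1}(A).
\]
We say that a PSD matrix $E$ \emph{encloses} a set $Y$ if $yy\T\preceq E$ for all $y\in Y$. For $E\succ0$ this means $y\T E^{-1}y\le1$. The span of $Y$ is $\langle Y\rangle$.

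\begin{lemma}\label{lem:G}
Let $A,A'$ be PSD, and let $A$ have rank at least $k$.
\begin{enumerate}
\item[(i)] $\detk(A')^{1/k}\le\detk(A)^{1/k}\cdot\tr(G(A)A')/k$.
\item[(ii)] If $A\preceq A'$, then $G(A')\preceq G(A)$ and $\lambda(A)\le\lambda(A')$.
\item[(iii)] $(A+\lambda(A)I)^{-1}\preceq G(A)\preceq\lambda(A)^{-1}I$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $\detk^{1/k}$ is concave and $1$-homogeneous on PSD matrices \cite{Gul97}. Part (i) is its tangent inequality at $A$.

For (ii) it suffices to take $A'=A+uu\T$. The polynomial $\det(zI+A+xuu\T+yvv\T)$ is real stable. It remains so after we differentiate $d-k$ times in $z$ and set $z=0$ \cite{BBL09}. Hence
\[
\detk(A+xuu\T+yvv\T)=a+bx+cy+hxy
\]
is real stable, which implies $ah\le bc$ \cite[Theorem 5.6]{Bra07}. Therefore $v\T G(A')v=\frac{c+h}{a+b}\le\frac ca=v\T G(A)v$.

Next, let $a_1,\dots,a_d$ be the eigenvalues of $A$, and let $e'_i$ be the elementary symmetric polynomials of all of them except $a_j$. The derivative of $e_k/e_{k-1}$ in $a_j$ has the sign of $(e'_{k-1})^2-e'_ke'_{k-2}$, which is nonnegative by Newton's inequalities. So $\lambda$ is monotone, and $e'_k/e'_{k-1}\le\lambda(A)$. Finally, $G(A)$ is diagonal in an eigenbasis of $A$, with $j$-th entry $e'_{k-1}/e_k=(a_j+e'_k/e'_{k-1})^{-1}$. Together with $e'_{k-1}\le e_{k-1}$, this gives (iii).
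\end{proof}

\subsection{Multisets and Local Search}
In the algorithms we assume that $V$ has rank at least $k$, since otherwise $\opt=0$. For a multiset $S$ of vectors of $V$, write
\[
A_S=\sum_{u\in S}uu\T,\qquad\Phi(S)=\detk(A_S),\qquad\tau_S(v)=v\T G(A_S)v .
\]
We use $+$ for the union of multisets. By Cauchy--Binet, $\Phi(S)$ is the sum of the squared volumes of the $\binom{|S|}k$ choices of $k$ elements of $S$. In particular $\Phi$ is affine in the multiplicity of a vector when all other terms are fixed, and
\[
\Phi(S+v)=(1+\tau_S(v))\,\Phi(S).
\]
By Lemma~\ref{lem:G}(ii), $\tau_S(v)$ can only decrease as $S$ grows. Define
\[
\rel(V)=\max_{x\ge0,\ \sum x_v=k}\detk\Big(\sum_{v\in V}x_vvv\T\Big)^{1/k},\qquad
\val(S)=\frac k{|S|}\Phi(S)^{1/k},\qquad
\gap(S)=\frac{\rel(V)}{\val(S)}\ge1 .
\]
Lemma~\ref{lem:G}(i) gives the following certificate:
\begin{equation}\label{eq:cert}
\tau_S(v)\le\theta\ \text{ for all }v\in V\quad\Longrightarrow\quad\gap(S)\le\theta|S|/k .
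\end{equation}

To \emph{shrink} $S$ to size $m\ge k$, repeatedly delete the element that leaves $\Phi$ largest.

\begin{lemma}\label{lem:shrink}
Shrinking $S$ to size $m$ gives $S'$ with $\Phi(S')\ge\Phi(S)\binom mk/\binom{|S|}k$ and $\val(S')\ge(1-k/m)\val(S)$. For $m=k$ it gives an $(e\cdot\gap(S))^k$-approximate solution. Moreover, $\opt\le\rel(V)^k\le e^k\opt$.
\end{lemma}
\begin{proof}
Since $\sum_{u\in S}\Phi(S-u)=(|S|-k)\Phi(S)$, a deletion never decreases $\Phi(S)/\binom{|S|}k$. The bound on $\val$ follows from $\binom mk/\binom{|S|}k\ge((m-k)/|S|)^k$. For $m=k$ we get $\Phi(S')\ge k!\,\Phi(S)/|S|^k\ge(\val(S)/e)^k$. Clearly $\opt\le\rel(V)^k$. Approximating the optimal weights by multisets gives $\rel(V)^k\le e^k\opt$.
\end{proof}

We also use the following operation on a multiset $W$ of size $2k$ and rank at least $k$.

\begin{mdframed}
\textsc{Update}$(W,v)$: while $\tau_W(v)>3$, add a copy of $v$ to $W$ and shrink $W$ to size $2k$.
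\end{mdframed}

Each such swap multiplies $\Phi(W)$ by at least $4\cdot\frac{k+1}{2k+1}>2$. For integer inputs, $1\le\Phi(W)\le\binom{2k}k2^{kL}$. Hence any sequence of updates makes at most $k(L+2)$ swaps.

The procedure \textsc{LocalSearch}$(U)$ starts with two copies each of $k$ independent vectors of $U$, and applies \textsc{Update} with vectors of $U$ until nothing changes. Its output $W$ has $\tau_W(u)\le3$ for all $u\in U$. By \eqref{eq:cert}, $\val(W)\ge\rel(U)/6$.

\subsection{Models}
A $p$-pass algorithm reads the vectors $p$ times in the same adversarial order. In the lower bounds it has an $s$-bit state. Its transitions may be arbitrary functions of the state, the current vector, the position in the stream, and a random string that is stored for free.

In a round of a protocol, the coordinator sends a message to each machine, and the machines then reply simultaneously. The coordinator produces the output. Local computation is not charged. In the lower bounds we also allow shared randomness and coordinator messages of any length.

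To \emph{estimate $\opt$ within $\gamma$} is to output a number in $[\opt/\gamma,\opt]$ with probability at least $2/3$. An algorithm that outputs the vectors of a $\gamma$-approximate solution does this as well.

\section{Determinant Maximization in Streams}\label{sec:stream}
In this section we prove Theorem~\ref{thm:up}. The first pass finds a multiset of gap $O(\ell_1)$, and each later pass takes a logarithm of the gap.

\subsection{The First Pass}
\begin{proposition}\label{prop:first}
In one pass, storing $O(kL)$ vectors, one can find a multiset of size $2k$ and gap at most $250\ell_1$.
\end{proposition}
\begin{proof}
Let $B$ consist of the first $k$ vectors of the stream that increase its rank. Suppose for the moment that $B$ is known in advance. Start with $W=B+B$ and run \textsc{Update}$(W,v)$ on each arriving vector $v$. Keep a multiset $Z$ that contains $B+B$ and every copy ever added to $W$. Then $|Z|\le k(L+4)$. At the end, output $S=\textsc{LocalSearch}(Z)$.

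Let $J$ be an optimal solution. For $v\in J$, let $W_v$ be the multiset $W$ just after $v$ is processed. Let $Z'$ be the smaller of the multisets $Z$ and $\sum_{v\in J}W_v$, so that $|Z'|/k\le\min\{L+4,2k\}\le5\ell_1$. Both multisets contain every $W_v$, so $\tau_{Z'}(v)\le3$ for all $v\in J$. Lemma~\ref{lem:G}(i) with $A'=A_J$ gives
\[
\rel(V)\le e\opt^{1/k}\le3e\,\Phi(Z')^{1/k}\le15e\,\ell_1\rel(Z)\le90e\,\ell_1\val(S).
\]

It remains to remove the assumption. Until the last vector of $B$ arrives, every input vector lies in the span of the vectors of $B$ that have already arrived. So its coordinate vector $\tilde u\in\mathbb Q^k$ in the basis $B$ is known. The vectors of $B$ themselves have unit coordinate vectors, whether or not they have arrived. For multisets inside $\langle B\rangle$ we have $\Phi(W)=\Phi(B)\det(\sum_{u\in W}\tilde u\tilde u\T)$, and \textsc{Update} only uses ratios of values of $\Phi$. We can therefore run it on the coordinate vectors until $B$ is complete.
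\end{proof}

\subsection{The Later Passes}
Let $S_0$ be a multiset of size $m\ge2k$, and put $\eps=k/m$.

\begin{mdframed}
\textsc{Refine}$(S_0)$: set $S=S_0$. For each arriving $v$, while $\tau_S(v)>\eps$, add a copy of $v$ to $S$. After the pass, return the multiset $S_1$ obtained by shrinking $S$ to size $m$.
\end{mdframed}

\begin{lemma}\label{lem:refine}
Let $\alpha=\gap(S_0)$, and let $|S|=(1+\mu)m$ at the end of the pass. Then $\tau_S(v)\le\eps$ for all $v\in V$, and
\begin{equation}\label{eq:refine}
(1-\eps)\gap(S_1)\le\gap(S)\le(1+\mu)\min\big\{1,\ \alpha e^{-\mu/(1+\eps)}\big\}.
\end{equation}
Consequently $\mu=O(1+\ln\alpha)$ and $\gap(S_1)\le\frac{1+\eps}{1-\eps}(1+\ln\alpha)$.
\end{lemma}
\begin{proof}
Each addition multiplies $\Phi$ by at least $1+\eps\ge e^{\eps/(1+\eps)}$. After $\mu m$ additions, $\Phi^{1/k}$ has grown by at least $e^{\mu/(1+\eps)}$, and so $\gap(S)\le(1+\mu)\alpha e^{-\mu/(1+\eps)}$. This holds at every moment of the pass. Since gaps are at least $1$, we get $\mu=O(1+\ln\alpha)$, and in particular the loops terminate.

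Just after $v$ is processed we have $\tau_S(v)\le\eps$, and this persists as $S$ grows. So \eqref{eq:cert} gives $\gap(S)\le1+\mu$. Lemma~\ref{lem:shrink} completes the proof of \eqref{eq:refine}.

Write $\mu=(1+\eps)(\ln\alpha+y)$. If $y\le0$, then $1+\mu\le(1+\eps)(1+\ln\alpha)$. If $y>0$, the right side of \eqref{eq:refine} is at most $(1+\eps)(1+\ln\alpha+y)e^{-y}\le(1+\eps)(1+\ln\alpha)$.
\end{proof}

\subsection{Main algorithm}
\begin{proof}[Proof of Theorem~\ref{thm:up}]
Run the first pass, and then run \textsc{Refine} $p-1$ times with $m=2k$. Since
\[
3(1+\ln(250\ell_j))\le250\,\ell_{j+1},
\]
the gap after pass $p$ is at most $250\ell_p$. Shrinking to size $k$ gives the first claim. The later passes store $O(k(1+\ln\ell_1))$ vectors. Each value of $\Phi$ is a coefficient of a characteristic polynomial, so the running time and the working space are polynomial.

For the second claim, replicate the output of the first pass to a size $m=O(k/\delta^2)$ with $\eps\le\delta^2/72$. This does not change its gap. After $\log^*\ell_1+O(1)$ passes the gap is $O(1)$. We continue until some pass has $\mu\le\delta$. At that point $\gap(S)\le1+\delta$, and we shrink $S$ to size $k$.

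To count the additional passes, consider one with $\mu>\delta$. Let $a=\ln\gap(S_0)$, $a'=\ln\gap(S_1)$ and $\bar\mu=\min\{\mu,1\}$. The function $\psi(x)=x/(1+\eps)-\ln(1+x)$ increases for $x\ge\eps$, and it is at least $x^2/6-\eps$ on $[0,1]$. So \eqref{eq:refine} gives
\[
a'\le\mu+2\eps\le2\mu,\qquad a-a'\ge\psi(\bar\mu)-2\eps\ge\bar\mu^2/8 .
\]
Thus $a-a'\ge\frac18\max\{\delta,\min\{1,a'/2\}\}^2$, and $a'\ge0$. There are $O(1)$ such passes with $a'\ge2$. For each $x\in[\delta,2]$ there are $O(1/x)$ with $a'\in[x,2x)$, and there are $O(1/\delta)$ with $a'<\delta$. Summing over $x=\delta,2\delta,4\delta,\dots$ gives $O(1/\delta)$ passes in total.
\end{proof}

\section{Interactive Spectral Spanners}\label{sec:dist}
In this section we prove Theorem~\ref{thm:dup}. We first treat one set of vectors in a space of small dimension, and then reduce to that case.

\subsection{Raising the Schatten Exponent}
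For a finite set $Y$, a matrix $X\succ0$ and an integer $t\ge1$, let
\[
w_t(Y,X)=\inf\{\tr((XE)^t):E\text{ encloses }Y\}.
\]
Every $y\in Y$ satisfies $y\T Xy\le w_t(Y,X)^{1/t}$, because $y\T Xy$ is at most the top eigenvalue of $X^{1/2}EX^{1/2}$.

\begin{lemma}\label{lem:schatten}
Let $\dim\langle Y\rangle=D$. Given $X\succ0$ and $t\ge1$, there is a set $U\subseteq Y$ of size $O(D^2)$ such that for every $0\prec X'\preceq X$,
\[
w_{t+1}(Y,X')\le w_t(Y,X)\cdot\max_{u\in U}u\T X'u .
\]
\end{lemma}
\begin{proof}
After a change of coordinates we may assume $X=I$. Put $q=t/(t+1)$. Let $\rho$ maximize $\tr\rho^q$ over the convex hull of $\{yy\T:y\in Y\}$, and let $c=\tr\rho^q$. By Carath\'eodory's theorem, $\rho$ is a convex combination of the matrices $uu\T$ over a set $U$ of size $O(D^2)$.

The matrix $\rho$ is positive definite on $\langle Y\rangle$. Otherwise, mixing in a small amount $\eta$ of the uniform distribution would gain $\Omega(\eta^q)$ and lose only $O(\eta)$. First-order optimality now gives $y\T\rho^{-1/(t+1)}y\le c$ for all $y\in Y$, with the inverse taken on $\langle Y\rangle$. Hence $E=c\rho^{1/(t+1)}$ encloses $Y$, and $E^{t+1}=c^{t+1}\rho$.

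We claim that $c^{t+1}\le w_t(Y,I)$. Let $E'\succ0$ enclose $Y$, so that $\tr(E'^{-1}\rho)\le1$. Work in an eigenbasis of $E'$, with eigenvalues $a_j$. Concavity of $x^q$ and H\"older's inequality give
\[
c\le\sum_j\rho_{jj}^q\le\Big(\sum_j\rho_{jj}/a_j\Big)^q\Big(\sum_ja_j^t\Big)^{1-q}\le(\tr E'^t)^{1/(t+1)}.
\]
Singular $E'$ follow by a limit, and the claim is proved.

Finally, let $z_1,z_2,\dots$ be an orthonormal eigenbasis of $X'^{1/2}EX'^{1/2}$, and put $f_j=X'^{1/2}z_j$. Since $\|f_j\|\le1$, Jensen's inequality gives $(f_j\T Ef_j)^{t+1}\le f_j\T E^{t+1}f_j$. Summing over $j$,
\[
\tr((X'E)^{t+1})\le\tr(X'E^{t+1})=c^{t+1}\tr(X'\rho)\le w_t(Y,I)\max_{u\in U}u\T X'u .\qedhere
\]
\end{proof}

To see what the lemma says, suppose that in round $t$ we name a subset of $Y$, and an adversary answers with $X_t\preceq X_{t-1}$ such that $u\T X_tu\le1$ on this subset. Naming the contact points of the John ellipsoid first gives $w_1(Y,X_1)\le D$. The lemma then keeps $w_t(Y,X_t)\le D$. After $r$ rounds, every $y\in Y$ has $y\T X_ry\le D^{1/r}$. The case $r=1$ is the dual form of a spectral spanner \cite{IMOR20}.

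\subsection{Main protocol}
Let $V_i$ be the input of machine $i$.

\paragraph{The first round.} If $V_i$ has rank at least $k$, the machine sends $S_i=\textsc{LocalSearch}(V_i)$, and we set $\lambda_i=\lambda(A_{S_i})$. Otherwise it runs \textsc{LocalSearch} inside $\langle V_i\rangle$, with the rank of $V_i$ in place of $k$, and we set $\lambda_i=0$. In both cases $|S_i|\le2k$, and
\begin{equation}\label{eq:enc}
3(A_{S_i}+\lambda_iI)\ \text{ encloses }V_i .
\end{equation}
In the first case this follows from Lemma~\ref{lem:G}(iii). In the second it holds because $G$ is then the inverse on $\langle V_i\rangle$. Let $P_i$ be the orthogonal projection onto $\langle S_i\rangle$, let $Y_i=P_iV_i$, and let $i^*$ maximize $\lambda_i$.

\paragraph{The later rounds.} After round $t$, the coordinator chooses a multiset $W_t$ of rank at least $k$ such that
\begin{equation}\label{eq:rule}
S_{i^*}\subseteq W_1\subseteq\dots\subseteq W_t,\qquad\tau_{W_t}(u)\le3\ \text{ for every $u$ received in rounds }1,\dots,t .
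\end{equation}
Put $X_t=G(A_{W_t})$. In round $t+1$ the coordinator broadcasts $W_t$. Machine $i$ applies Lemma~\ref{lem:schatten} to $(Y_i,X_t,t)$, and for each vector of the resulting set it sends one preimage in $V_i$.

\begin{lemma}\label{lem:proto}
For every choice satisfying \eqref{eq:rule}, $\gap(W_r)\le54k^{1/r}|W_r|/k$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:G}, $X_1\succeq X_2\succeq\dots\succ0$ and $\lambda_iX_t\preceq I$ for all $i$ and $t$. Let $v\in V_i$ and $z=v-P_iv$. By \eqref{eq:enc}, $\|z\|^2\le3\lambda_i$, so $z\T X_tz\le3$. Also $3(A_{S_i}+\lambda_iP_i)$ encloses $Y_i$, and hence
\[
w_1(Y_i,X_1)\le3(3\cdot2k+2k)=24k .
\]
If machine $i$ sends $u$ in round $t+1$, the triangle inequality gives $(P_iu)\T X_{t+1}(P_iu)\le(2\sqrt3)^2=12$. So Lemma~\ref{lem:schatten} yields $w_r(Y_i,X_r)\le2k\cdot12^r$. For every $v\in V_i$ we conclude that
\[
\tau_{W_r}(v)\le\Big(\sqrt{12(2k)^{1/r}}+\sqrt3\Big)^2\le54k^{1/r}.
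\]
Now apply \eqref{eq:cert}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dup}]
Put $W_0=S_{i^*}$, and obtain $W_t$ by adding to $W_{t-1}$ the output of \textsc{LocalSearch} on all vectors received so far. Then \eqref{eq:rule} holds and $|W_r|\le2k(r+1)$. Lemmas~\ref{lem:proto} and~\ref{lem:shrink} give the first claim.

For the second claim we run the protocol in phases, reusing the messages of the first round. A phase starts with a multiset $S$ of size $2k$ and gap at most $\alpha$. The case $r=1$ above provides one with $\alpha=O(k)$. Set $W_0=S+S_{i^*}$, and enforce \eqref{eq:rule} by adding, one at a time, received vectors $u$ with $\tau_W(u)>3$. After $j$ additions,
\[
1\le\gap(W)\le\alpha\cdot\frac{4k+j}{2k}\cdot4^{-j/k}.
\]
So $|W_r|=O(kh)$, where $h=1+\ln\alpha$. Choose $r=\lceil\ln k/\ln h\rceil$, so that $k^{1/r}\le h$. By Lemma~\ref{lem:proto}, shrinking $W_r$ to size $2k$ gives gap $O(h^2)$. The phase uses $r-1\le\ln k/\ln h$ new rounds.

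As long as $h$ exceeds a suitable constant, its next value $O(1)+2\ln h$ is at most $\sqrt h$. Thus $\ln h$ at least halves in each phase, and the numbers of rounds are dominated by a geometric series with sum $O(\log k)$. The final gap is $O(1)$.
\end{proof}

\section{Applications}\label{sec:app}
\begin{proof}[Proof of Corollary~\ref{cor:john}]
Run the second algorithm of Theorem~\ref{thm:up} with $k=d$. Let $S$ be the multiset of its last pass, before shrinking, and put $M=\frac d{|S|}A_S$. Here $G(A_S)=A_S^{-1}$. So Lemma~\ref{lem:refine} gives $v\T M^{-1}v\le|S|/m\le1+\delta$ for all $v\in V$.

For the converse, recall that the smallest origin-centered ellipsoid containing $V$ is $\{z:z\T M^{-1}z\le1\}$, where $M$ is the optimal matrix in the definition of $\rel(V)$ \cite{KW60}. An approximation of its volume within $C^d$ therefore estimates $\rel(V)^d$ within $C^{2d}$. By Lemma~\ref{lem:shrink}, it estimates $\opt$ within $(eC^2)^d$. Theorem~\ref{thm:low} then gives $\ell_{\max\{p,2\}}=O_C(1)$.
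\end{proof}

\section{Lower Bounds}\label{sec:low}
In this section $d=k$; appending zero coordinates extends the results to $d>k$. We build two input distributions whose optima are far apart, and show that no algorithm can tell them apart. The \emph{advantage} of an algorithm with a one-bit output is the absolute difference of its acceptance probabilities under the two distributions.

\begin{definition}
Distributions $(\cD^1,\cD^0)$ on inputs in $\R^k$ are \emph{$(\beta,R)$-separated} if all vectors have squared norm at most $R$, and for some number $\Delta$ the following hold.
\begin{itemize}
\item Every input from $\cD^1$ contains $k$ orthogonal vectors of norm at least $1$ whose squared norms have product $\Delta$.
\item With probability at least $0.99$, an input from $\cD^0$ is enclosed by a matrix $E\succeq I/k$ with $\det E\le\Delta/\beta^k$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:round}
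Let $2^L\ge4k^2R$. An algorithm that estimates $\opt$ on integer inputs within a factor less than $(\beta/9)^k$ yields an algorithm with the same resources and advantage at least $0.3$ on any $(\beta,R)$-separated pair.
\end{lemma}
\begin{proof}
Replace each $v$ by a nearest integer point to $kv$. Append the standard basis, so that the input has full rank. All squared norms are at most $4k^2R$.

Under $\cD^1$, the scaled orthogonal vectors form a matrix whose singular values are at least $k$. The rounding error has operator norm at most $k/2$. So $\opt\ge(k/2)^{2k}\Delta$.

Under $\cD^0$, when $E$ exists, each new vector has length at most $k+k/2$ in the norm defined by $E^{-1}$. Hadamard's inequality gives $\opt\le(3k/2)^{2k}\Delta/\beta^k$. Comparing the estimate with this value distinguishes the two cases.
\end{proof}

We use two standard facts.
\begin{description}
\item[(P)] The projection of a uniform unit vector in $\R^{mD}$ onto a fixed $D$-dimensional subspace has squared norm greater than $8/m$ with probability at most $e^{-2D}$ \cite[Lemma 2.2(b)]{DG03}.
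\item[(I)] Let $Y$ include a uniform bit $b$, and suppose the mutual information satisfies $I(Y;Z)\le\eta$ bits. If $Z$ is replaced by an independent copy, the advantage in guessing $b$ of any randomized function of $(Y,Z)$ changes by at most $2\sqrt\eta$.
\end{description}
Fact (I) follows from Pinsker's inequality, since the advantage equals $|2\Pr[\text{output}=b]-1|$.

\subsection{Construction of a Hard Input}
Fix integers $p\ge1$, $N\ge1$ and $T_1\ge50$. Put $h_1=0$, and for $t\ge2$ put
\[
h_t=2^{6T_{t-1}},\qquad T_t=h_t^2 .
\]
Let $d_0=\lfloor k/(T_1\cdots T_p)\rfloor$ and $d_t=T_td_{t-1}$. Let $R_0=1$ and $R_t=4^{T_t}R_{t-1}$. Then $R_t\le2^{4T_t}$, and so
\begin{equation}\label{eq:h}
h_t\ge32T_1R_{t-1}\qquad\text{for }t\ge2 .
\end{equation}
Figure~1 defines a distribution $\cD_t^b$ on streams in $\R^{d_t}$ for $b\in\{0,1\}$. We write $\bar\cD_t$ for the equal mixture of $\cD^0_t$ and $\cD^1_t$.

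\begin{mdframed}[frametitle={Figure 1: A Hard Input for Streaming Algorithms}]
The stream $\cD_0^1$ is the standard basis of $\R^{d_0}$, and $\cD_0^0$ is $d_0$ zero vectors. For $t\ge1$, set $K_1=\R^{d_t}$ and run the following \emph{stage} for $i=1,\dots,T_t-h_t$. The subspace $K_i$ has dimension $m_id_{t-1}$, where $m_i=T_t-i+1$.
\begin{enumerate}
\item Draw independent uniform linear isometries $U_{i,1},\dots,U_{i,N}$ from $\R^{d_{t-1}}$ into $K_i$, and a uniform index $J_i\in[N]$.
\item Independently, draw the \emph{special} copy $X_{i,J_i}\sim\cD_{t-1}^b$, and a \emph{decoy} $X_{i,j}\sim\bar\cD_{t-1}$ for each $j\ne J_i$.
\item Output the streams $2^iU_{i,1}X_{i,1},\ \dots,\ 2^iU_{i,N}X_{i,N}$, one after another.
\item Let $B_i$ be the image of $U_{i,J_i}$, and set $K_{i+1}=K_i\cap B_i^\perp$.
\end{enumerate}
Finally, output an orthonormal basis of the remaining subspace $K=K_{T_t-h_t+1}$, scaled by $\sqrt{R_t}$.
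\end{mdframed}

The stream $\cD_p^b$ has a fixed length, which is at most $kN^p$. We \emph{pad} it to dimension $k$ by adding $k-d_p$ new coordinates and their unit vectors.

\begin{lemma}\label{lem:sep}
If $d_0\ge\log_2k$ and $k^2N^pe^{-2d_0}\le0.01$, then the padded pair $(\cD_p^1,\cD_p^0)$ is $(T_1/(64e),R_p)$-separated.
\end{lemma}
\begin{proof}
By induction, squared norms at level $t$ are at most $R_t$. The space $\R^{d_t}$ is the orthogonal sum of $K$ and the blocks $B_i$. For $b=1$, the special copies and the final basis therefore supply an orthogonal basis with norms at least $1$. The product of its squared norms is
\[
\Delta_t=R_t^{h_td_{t-1}}\prod_i\big(4^{id_{t-1}}\Delta_{t-1}\big),\qquad\Delta_0=1 .
\]

Now let $b=0$, and consider a decoy vector $v=2^iU_{i,j}x$ at level $t$. Given $K_i$, the isometry $U_{i,j}$ is independent of $x$ and of the blocks $B_l\subseteq K_i$ with $l\ge i$. By (P), for each such $l$, except with probability $e^{-2d_0}$ the projection of $v$ onto $B_l$ satisfies
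\begin{equation}\label{eq:spread}
\|\Pi_{B_l}v\|^2\le8\cdot4^iR_{t-1}/m_i .
\end{equation}
We need \eqref{eq:spread} for the decoy vectors of the top instance and of every instance nested in it through special copies. These vectors correspond to distinct positions of the stream. So with probability at least $0.99$, all these inequalities hold. Assuming this, we construct enclosing matrices $E_t\succeq I/T_1$ for these instances.

At level $1$, take
\[
E_1=\bigoplus_l\frac{16\cdot4^l}{m_l}I_{B_l}.
\]
The special vectors are zero. A decoy vector from stage $i$ has
\[
v\T E_1^{-1}v\le\sum_{l\ge i}4^{i-l}\frac{m_l}{2m_i}\le\frac23 .
\]
Moreover, $\det E_1/\Delta_1=(16^{T_1}/T_1!)^{d_0}\le\beta^{-d_1}$, where $\beta=T_1/(16e)\ge1$.

At level $t\ge2$, let $E^{(l)}$ be the matrix for the special copy of stage $l$, and take
\[
E_t=R_tI_K\oplus\bigoplus_l4^l\,U_{l,J_l}E^{(l)}U_{l,J_l}\T .
\]
This encloses the special copies and the final basis. For a decoy vector from stage $i$ we have $m_i>h_t$ and $i<T_t$. So \eqref{eq:spread} and \eqref{eq:h} give
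\[
v\T E_t^{-1}v\le4^{i-T_t}+\sum_{l\ge i}4^{i-l}\,\frac{8T_1R_{t-1}}{h_t}\le\frac14+\frac13 .
\]
Also, $\det E_t/\Delta_t=\prod_l(\det E^{(l)}/\Delta_{t-1})$. Hence $\det E_p/\Delta_p\le\beta^{-\nu}$, where
\[
\nu=d_p\prod_{t=2}^p(1-1/h_t)\ge k\,(1-1/d_0-2/h_2).
\]
Since $\beta\le2^{d_0}$ and $\beta\le2^{h_2/2}$, we get $\beta^\nu\ge(\beta/4)^k$. Extend $E_p$ by the identity on the padding coordinates.
\end{proof}

\subsection{Lower Bound for Passes}
Let $\adv_t(s)$ be the largest advantage of a $t$-pass, $s$-bit algorithm on $(\cD_t^1,\cD_t^0)$, where the algorithm may read real vectors. Clearly $\adv_0(s)=0$.

\begin{lemma}\label{lem:elim}
For $t\ge1$, $\adv_t(s)\le T_t\big(\adv_{t-1}(2s)+2\sqrt{s/N}\big)$.
\end{lemma}
\begin{proof}
Fix the random string of an algorithm $\mathcal A$. Move from $\cD_t^0$ to $\cD_t^1$ by changing the bit of one special copy at a time. It suffices to bound the advantage of $\mathcal A$ in the step that changes stage $i$.

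Draw the bit $b$ of this special copy uniformly. Let $Y_j$ be the copy $X_{i,j}$ together with its bit, and write $J=J_i$. Let $\Gamma$ consist of all data of the earlier stages and the isometries of stage $i$. Let $F$ consist of all data after stage $i$. The $Y_j$ are i.i.d.\ and independent of $(\Gamma,J,F)$, and $J$ is independent of $\Gamma$.

Let $\omega$ be the state of $\mathcal A$ at the end of stage $i$ in the first pass. It is a function of $\Gamma$ and $Y_1,\dots,Y_N$. Put $Z=(\Gamma,J,Y_{<J},\omega,F)$. Given $(\Gamma,J)$, the variable $F$ is independent of all the $Y_j$ and of $\omega$. The chain rule therefore gives
\[
I(Y_J;Z)=I(Y_J;\omega\mid\Gamma,J,Y_{<J})=\frac1N\sum_jI(Y_j;\omega\mid\Gamma,Y_{<j})\le\frac sN .
\]

Let $\sigma$ be the state of $\mathcal A$ just after the special copy in the first pass. Given $(Y_J,Z)$, the remaining copies $Y_{>J}$ are i.i.d.\ conditioned on the event that they take $\mathcal A$ from state $\sigma$ to state $\omega$. This conditional law depends only on $(Z,\sigma)$. We define it arbitrarily when the event has probability zero.

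We now build a $(t-1)$-pass algorithm $\mathcal B$ whose input $X$ plays the role of the special copy. The random string of $\mathcal B$ contains a sample of $Z$. For each possible $\sigma$, it also contains a sample of $Y_{>J}$ from the above law. From $Z$ alone, $\mathcal B$ can compute the state of $\mathcal A$ at the end of the first pass, by running it from $\omega$ on $F$. If $t=1$, this determines the output.

If $t\ge2$, then $Z$ also determines the two states in which $\mathcal A$ enters the special copy in its first and second passes. During its own first pass, $\mathcal B$ runs \emph{both} of these on $2^iU_{i,J}X$. The first run yields $\sigma$, which $\mathcal B$ stores and uses to select its sample of $Y_{>J}$. From then on, $\mathcal B$ knows the whole stream except $X$. It finishes the second pass of $\mathcal A$, and simulates passes $3,\dots,t$ with its own passes $2,\dots,t-1$. It never stores more than two states.

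If $(Y_J,Z)$ had its true joint law, then $b$ and the output of $\mathcal B$ would have the same joint law as $b$ and the output of $\mathcal A$. In the actual run of $\mathcal B$, the variable $Z$ is independent of the input. By (I), the advantage of $\mathcal A$ in this step is at most $\adv_{t-1}(2s)+2\sqrt{s/N}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
By decreasing $c$, we may assume that $\min\{L,k/\log_2s\}$ (if $p=1$) or $\ell_p$ (if $p\ge2$) exceeds any fixed constant. Then $k$ is large and $p\le\log^*k+O(1)$. Put $N=s^7$.

For $p=1$, take $T_1=\lfloor c_0\min\{L,k/\log_2s\}\rfloor$ for a small constant $c_0\le1/100$. Then $d_0\ge\lfloor(\log_2s)/c_0\rfloor$.

For $p\ge2$, take $T_1=\lfloor\ell_p/100\rfloor$. If $t<p$ and $T_t\le\ell_{p-t+1}/100$, then
\[
T_{t+1}\le2^{0.12(1+\ln\ell_{p-t})}\le(e\,\ell_{p-t})^{1/10}\le\ell_{p-t}/100,
\]
because $\ell_{p-t}\ge\ell_p$ is large. By induction, $T_p\le L/100$ and $T_1\cdots T_p\le T_p^2\le(ek)^{1/5}$. So $d_0\ge k^{3/4}$, while $\log_2N\le7\sqrt k$.

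In both cases the hypotheses of Lemma~\ref{lem:sep} hold. We also have $4k^2R_p\le4\cdot2^{L/2}\cdot2^{L/25}\le2^L$. By Lemma~\ref{lem:elim} and $T_1\cdots T_p\le k$,
\[
\adv_p(s)\le2pk\sqrt{2^ps/N}\le2/\sqrt s<0.3 .
\]
Lemma~\ref{lem:round} now gives $\gamma\ge(T_1/(576e))^k$.
\end{proof}

\subsection{Lower Bound for Rounds}\label{sec:rounds}
To prove Theorem~\ref{thm:dlow}, choose a small constant $c_0$ and set
\[
m=\left\lfloor\frac{c_0(k/\log_2s)^{1/r}}{\log_2k}\right\rfloor,\qquad T=m\lceil\log_2k\rceil,\qquad N=s^7 .
\]
We may assume that $m$ exceeds a large constant. Put $d_0=\lfloor k/(T+m-1)^r\rfloor$ and $d_t=(T+m-1)d_{t-1}$. Then $d_0\ge\lfloor(3c_0)^{-r}\log_2s\rfloor\ge10r\log_2s$. Figure~2 defines distributions $\cM_t^b$ on inputs for at most $(T+1)^t$ machines. We write $\bar\cM_t$ for their equal mixture.

\begin{mdframed}[frametitle={Figure 2: A Hard Input for Distributed Protocols}]
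In $\cM_0^b$, a single machine holds $\cD_0^b$. For $t\ge1$:
\begin{enumerate}
\item Split a Haar random $d_t\times d_t$ orthogonal matrix into column blocks $Q_0,Q_1,\dots,Q_T$. The block $Q_0$ has $(m-1)d_{t-1}$ columns and image $H$. Each other block $Q_i$ has $d_{t-1}$ columns and image $B_i$. One machine holds the columns of $Q_0$.
\item For each $i\in[T]$, independently draw a special copy $X^i\sim\cM_{t-1}^b$. For each machine $a$ of this copy, create a machine $(i,a)$.
\item Machine $(i,a)$ holds $U_1X_1,\dots,U_NX_N$, generated as follows. Choose $J\in[N]$ uniformly, and set $U_J=Q_i$ and $X_J=X^i_a$. For $j\ne J$, let $U_j$ be a uniform isometry into $H\oplus B_i$, and draw the decoy $X_j$ from the marginal law of machine $a$ in $\bar\cM_{t-1}$. All these choices are independent, also across machines.
\end{enumerate}
\end{mdframed}

\begin{lemma}\label{lem:dsep}
After padding to dimension $k$, the pair $(\cM_r^1,\cM_r^0)$ is $(m/64,1)$-separated.
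\end{lemma}
\begin{proof}
All norms are at most $1$, and for $b=1$ the input contains an orthonormal basis. So $\Delta=1$.

Let $b=0$. The input has at most $k^2N^r$ vectors, and $k^2N^re^{-2d_0}\le0.01$. By (P), with probability at least $0.99$ every decoy vector of a machine $(i,a)$ has squared projection at most $8/m$ onto $B_i$. As before, we require this in the top instance and in all instances nested through special copies. Define
\[
E_0=\frac{16}mI,\qquad E_t=2I_H\oplus\bigoplus_iQ_iE^{(i)}Q_i\T,
\]
where $E^{(i)}$ is the matrix for $X^i$. Then $E_t\succeq\frac{16}mI$. This matrix encloses the special copies and the columns of $Q_0$. Each decoy vector satisfies $v\T E_t^{-1}v\le\frac12+\frac m{16}\cdot\frac8m=1$.

Finally, $\det E_r\le16^km^{-\nu}$ with $\nu=T^rd_0$. Since $m^r\le k$, we have $rm/T\le1/\log_2m$. Hence
\[
\nu\ge k(1-1/d_0)(1-rm/T)\ge k(1-2/\log_2m),
\]
which gives $m^\nu\ge(m/4)^k$.
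\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dlow}]
Let $\adv_t$ be the largest advantage of a $t$-round protocol on $(\cM_t^1,\cM_t^0)$, so that $\adv_0=0$. We claim that
\begin{equation}\label{eq:relim}
\adv_t\le T\big(\adv_{t-1}+2\sqrt{ks/N}\big).
\end{equation}
Fix the randomness of a protocol, and change the bits of the special copies one at a time. In the step that changes $X^i$, draw its bit $b$ uniformly and put $Y=(b,X^i)$. Let $\Gamma$ consist of the top-level matrices $Q$ and $U$, the top-level indices $J$, and all copies and decoys of the blocks other than $i$. Then $\Gamma$ is independent of $Y$. Let $\Pi=(\Pi_a)_a$ be the first messages of the machines $(i,a)$.

Consider one machine $(i,a)$, and let $\mathbf U=(U_1,\dots,U_N)$ be its isometries. Given the subspace $H\oplus B_i$, the matrix $Q_i$ is a uniform isometry into it. So $J$ is uniform and independent of $\mathbf U$. The inputs $X_1,\dots,X_N$ of this machine are i.i.d.\ and independent of $\Gamma$. The message $\Pi_a$ is a function of these inputs and of $\mathbf U$. Therefore
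\[
I(X^i_a;\Pi_a\mid\Gamma)=\frac1N\sum_jI(X_j;\Pi_a\mid\mathbf U)\le\frac sN .
\]
Given $(\Gamma,Y)$, the messages $\Pi_a$ are independent, and $\Pi_a$ depends on $Y$ only through $X^i_a$. It follows that
\[
I(Y;\Gamma,\Pi)\le\sum_aI(X_a^i;\Pi_a\mid\Gamma)\le ks/N .
\]

We obtain a $(t-1)$-round protocol for $X^i$ as follows. Sample $(\Gamma,\Pi)$ from shared randomness. Machine $a$ privately samples its decoys conditioned on $(\Gamma,X^i_a,\Pi_a)$, arbitrarily if this conditioning is impossible. It then plays machine $(i,a)$ in rounds $2,\dots,t$. The coordinator plays all other machines, whose inputs it knows from $\Gamma$.

Under the true law of $(Y,\Gamma,\Pi)$, the decoys of different machines are conditionally independent with exactly these laws. The simulation would then be exact. In the actual run, $(\Gamma,\Pi)$ is independent of $Y$, so (I) proves \eqref{eq:relim}.

Since $T^r\le k$, we get $\adv_r\le2rk\sqrt{ks/N}\le2/\sqrt s<0.3$. The padding vectors are fixed and can be given to any machine. Lemmas~\ref{lem:dsep} and~\ref{lem:round} give $\gamma\ge(m/576)^k$, with $2^L=4k^2$.
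\end{proof}

\subsection{The Base $e$ Is Optimal}
\begin{proposition}\label{prop:e}
Suppose a randomized $p$-pass, $s$-bit algorithm with $ps\le2^{\sqrt k}$ estimates $\opt$ within $\gamma$ on all inputs with $d=k$ and $L=5k$. Then $\gamma\ge e^{k-O(k^{3/4}\log k)}$.
\end{proposition}
\begin{proof}
Let $N=\lceil4^{\sqrt k}\rceil$ and $q=\lceil k^{3/4}\rceil$, and draw $N$ independent Haar orthogonal $k\times k$ matrices. Any $k$ columns taken from distinct matrices are independent uniform unit vectors. By Gram--Schmidt, their squared determinant $\xi$ is a product of independent variables $\xi_1,\dots,\xi_k$. Here $\xi_j$ is the squared norm of the first $j$ coordinates of a uniform unit vector. Thus
\[
\mathbb E\,\xi^q=\prod_{j=1}^k\prod_{a=0}^{q-1}\frac{j+2a}{k+2a}\le\eta^q,\qquad\eta=\prod_{j=1}^k\frac{j+2q}k=\binom{k+2q}k\frac{k!}{k^k}.
\]
There are at most $(Nk)^k$ such choices of columns. By Markov's inequality, we can fix the matrices so that every choice has
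\[
\xi\le\eta(2Nk)^{k/q}=e^{-k+O(k^{3/4}\log k)}.
\]

In the $k$-party disjointness problem, the players hold subsets of $[N]$. These subsets are either pairwise disjoint, or share one element and are otherwise disjoint. Deciding which case holds requires $\Omega(N/k)$ bits of randomized communication \cite{Gro09}.

For each $j$ in its set, player $i$ puts column $i$ of matrix $j$ into the stream. If there is a common element, the stream contains an orthonormal basis. Otherwise all columns come from distinct matrices. Rounding the entries to multiples of $4^{-k}$ changes each determinant by at most $(1+\sqrt k\,4^{-k})^k-1\le e^{-k}$ for large $k$. Scaling by $4^k$ then gives integer vectors with $L=5k$. So a smaller $\gamma$ than claimed would decide disjointness with $pks=o(N/k)$ bits, a contradiction.
\end{proof}

\end{document}
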